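\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Tate conjecture and the Shafarevich conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
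\keywords{Tate conjecture, good reduction, period maps, heights, semisimplicity}
\subjclass{11G, 14C, 14D, 14F}

\begin{abstract}
We prove that the algebraicity of Tate classes over number fields implies the Shafarevich conjecture for every family of smooth projective varieties whose period map has discrete fibres. In particular, it implies the conjecture of Javanpeykar and Loughran for hypersurfaces of every degree and dimension. No other conjecture is assumed.

We also prove that it implies the semisimplicity of cohomology with $\F_\ell$-coefficients for all large $\ell$.
\end{abstract}
\maketitle

\section*{Introduction}

For a smooth projective scheme $X$ over a number field $K$, write $\bar X=X\times_K\bar K$, and let $G_K$ be the absolute Galois group of $K$.

\begin{conj}[Tate]\label{tate}
For every such $X$ and every prime $\ell$:

$T_\ell(X)$: the maps $CH^j(X)\otimes\Q_\ell\to H^{2j}(\bar X,\Q_\ell(j))^{G_K}$ are onto.
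\end{conj}

Now let $\sM$ be a separated Deligne--Mumford stack of finite type over $\Z[1/N]$, for instance a separated scheme. Let $f:\sX\to\sM$ be smooth and projective, with geometrically connected fibres of dimension $d$. We call $f$ a {\it Torelli family} if, for some $n$, the local period maps of $R^nf_*\Q$ on $\sM_\C$ have discrete fibres. This holds whenever the infinitesimal Torelli theorem does.

\begin{conj}[Shafarevich conjecture for Torelli families]\label{shaf}
If $\sM$ carries a Torelli family, then for every number field $K$ the objects of $\sM(\sO_K[1/N])$ fall into finitely many isomorphism classes over $\bar K$.
\end{conj}

For abelian varieties this is Faltings' theorem \cite{Fa83}. For complete intersections it was put forward by Javanpeykar and Loughran \cite{JL}, who related it to the Lang--Vojta conjecture. Lawrence and Venkatesh \cite{LV} proved that hypersurfaces over $\Z[1/N]$ of large dimension and still larger degree are not Zariski dense in their moduli space. Lawrence and Sawin \cite{LS} proved finiteness for hypersurfaces in abelian varieties of dimension at least four. In general, the number of integral points of height at most $B$ is $O(B^\epsilon)$ \cite{ELV}.

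Moonen \cite{Mo} showed that Conjecture \ref{tate} forces the Galois representations to be semisimple. With a lemma of Faltings, it follows that the fibres at integral points have only finitely many cohomologies {\it up to isogeny}. This does not yet bound the number of points, because one rational Hodge structure contains infinitely many lattices.

\begin{qn}
Does Conjecture \ref{tate} imply Conjecture \ref{shaf}?
\end{qn}

Our main result is a positive answer (Theorem \ref{main}):

\smallskip
{\it The Tate conjecture implies the Shafarevich conjecture for all Torelli families, over all number fields.}

\smallskip
For example, it implies that integral forms of given degree $\geq3$ and given nonzero discriminant, in any given number of variables, fall into finitely many classes (Corollary \ref{forms}). What we prove is the implication; both conjectures remain open.

The proof follows the plan of \cite{Fa83} and uses a variant of Kato's height of a motive \cite{Ka}. Kato conjectured a Northcott property for his height and deduced cases of the Tate conjecture from it. The variation of that height under isogeny was studied by Koshikawa \cite{Ko}, and the computation in \S\ref{values} is close to his. At the bad primes we use Hodge--Tate norms, an idea taken from Pila, Shankar and Tsimerman \cite{PST}. Nothing need then be assumed about the reduction at these primes.

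The arithmetic input is that one-dimensional pieces of cohomology modulo $\ell$ are Tate twists up to bounded order (Lemma \ref{det}). In the last section we combine this with the observability criterion used by Andr\'e \cite{A23}, and obtain (Theorem \ref{modl}):

\smallskip
{\it The Tate conjecture for a single prime implies that $H^*(\bar X,\F_\ell)$ is semisimple for all large $\ell$.}

\smallskip
Cadoret, Hui and Tamagawa \cite{CHT} showed that in positive characteristic the Tate and semisimplicity conjectures pass from $\Q_\ell$ to $\F_\ell$ for large $\ell$. The statement above is the semisimplicity half of this passage over number fields. We also show that the other half would imply Larsen's maximality conjecture.

\section{Determinants modulo $\ell$}

We write $\omega$ for the cyclotomic character modulo $\ell$.

Let $E/\Q_\ell$ be finite and unramified, with integers $\sO$ and residue field $\kappa$. Let $V$ be a crystalline representation of $G_E$ such that the filtration of $D_{cris}(V)$ has its jumps in $[0,\ell-2]$. We use the following facts, in covariant form.

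\smallskip
(F1) (\cite{FL}; see also \cite{Br}.) There is a functorial bijection $T\mapsto M(T)$, preserving inclusions, from stable lattices in $V$ to strongly divisible lattices in $D_{cris}(V)$. If $\ell T\subset T'\subset T$, the cokernel of the injection $\gr^aM(T')\to\gr^aM(T)$ is a $\kappa$-vector space, say of dimension $r_a$. One has $\sum r_a=\dim T/T'$, and inertia acts on $\det(T/T')$ by $\omega^{-t}$, where $t=\sum ar_a$.

\smallskip
(F2) (\cite{FM}, \cite{Fa89}.) Let $\sX$ be smooth and projective over $\sO$, of relative dimension at most $d$, with torsion-free Hodge cohomology. If $\ell>2d+2$, then $T=H^n(\sX_{\bar E},\Z_\ell)$ is torsion-free, and $M(T)=H^n_{dR}(\sX/\sO)$ with its Hodge filtration. The comparison isomorphism is compatible with algebraic correspondences.

\smallskip
The next lemma is unconditional. For abelian varieties the argument is in \cite{Fa83}.

\begin{lemma}\label{det}
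Let $Z$ be a smooth projective $\Q$-scheme and $w\geq0$. There are integers $e\geq1$ and $\ell_1$ with the following property. If $\ell>\ell_1$ and $W$ is a $G_\Q$-subquotient of $H^w(\bar Z,\F_\ell)$ of dimension $r$, then $wr$ is even, and the character $\det W\cdot\omega^{wr/2}$ is unramified at $\ell$ and of order dividing $e$.
\end{lemma}

\begin{proof}
Let $b$ be the $w$-th Betti number, and let $S$ be a finite set of primes outside which $Z$ has good reduction. For large $\ell$, (F1) and (F2) give an integer $t\in[0,wb]$ such that $\psi=\det W\cdot\omega^t$ is unramified outside $S$.

By de Jong's alterations, there is an $e$ independent of $\ell\notin S$ such that the $e$-th power of any element of an inertia group above $S$ acts unipotently on $H^w(\bar Z,\Q_\ell)$ \cite[6.3.2]{Be}. Thus $\psi^e$ is unramified at every finite prime. By Minkowski's theorem, $\psi^e=1$.

Fix a prime $p\notin S$ and take $\ell\neq p$. The eigenvalues of the geometric Frobenius at $p$ on $H^w$ are algebraic integers independent of $\ell$, of absolute value $p^{w/2}$. Evaluating $\psi^e$ on this Frobenius gives
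$$\alpha^e\equiv p^{et}$$
modulo a prime above $\ell$, where $\alpha$ is a product of $r$ of the eigenvalues. The pair $(\alpha,t)$ ranges over a finite set independent of $\ell$. So for large $\ell$ the congruence is an equality, and absolute values give $t=wr/2$.
\end{proof}

\section{Heights and the Shafarevich conjecture}

\subsection{The height.}
Fix $n$, $d$ and $N$. Call a scheme $\sX$ over $\sO_K[1/N]$ {\it good} if it is smooth and projective, its fibres are geometrically connected of dimension $d$, and all the modules $H^b(\sX,\Omega^a)$ are projective. Let $X$ be its generic fibre. Put
$$\lambda(\sX)=\bigotimes_a\big(\det H^{n-a}(\sX,\Omega^a)\big)^{\otimes a},$$
$$\Lambda_\ell(X)=H^n(\bar X,\Z_\ell)/\text{torsion},\qquad V_\ell(X)=H^n(\bar X,\Q_\ell).$$
For each embedding $\sigma$ of $K$ in $\C$ or in some $\C_\ell$ (with $|\ell|=\ell^{-1}$), we define a norm $\|\cdot\|_\sigma$ on the line $\lambda_\sigma$ obtained by extension of scalars.

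\smallskip
$i)$ If $\sigma:K\to\C_\ell$ and $\ell\nmid N$, we take the norm given by the integral structure $\lambda(\sX)$.

\smallskip
$ii)$ If $\sigma:K\to\C_\ell$ and $\ell\mid N$, we filter the Hodge--Tate decomposition
$$V_\ell(X)\otimes\C_\ell=\bigoplus_aH^{n-a}(X,\Omega^a)\otimes_\sigma\C_\ell(-a)$$
by the partial sums over $a\leq c$. The lattice $\Lambda_\ell(X)$ defines a norm on the left side, hence subquotient norms on the graded pieces. Giving norm one to the generators of $\Z_\ell(-a)$ and taking determinants, we get a norm on $\lambda_\sigma$. We use the comparison isomorphism of \cite{Sch}; see \cite[\S3]{BS} for its compatibility with algebraic correspondences.

\smallskip
$iii)$ If $\sigma:K\to\C$, the Hodge decomposition identifies $\lambda_\sigma\otimes\overline{\lambda_\sigma}$ with $(\det H^n(X_\sigma,\C))^{\otimes n}$, up to sign. Let $\epsilon$ generate the determinant of $\Lambda_\sigma(X)=H^n(X_\sigma,\Z)/\text{torsion}$. As in \cite{Ka}, we put
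$$\|s\|_\sigma^2=|s\otimes\bar s/\epsilon^{\otimes n}|.$$

\begin{defn}
For $0\neq s\in\lambda(\sX)\otimes K$, set
$$h(\sX)=-\frac1{[K:\Q]}\sum_\sigma\log\|s\|_\sigma .$$
\end{defn}

The sum is finite, and it is independent of $s$ by the product formula. The number $h(\sX)$ does not change when $K$ is enlarged. It may depend on $N$.

\subsection{Finiteness of the set of heights.}\label{values}

\begin{prop}\label{fin}
Assume Conjecture \ref{tate}. Fix $K$ and $b$, and suppose that $N$ is divisible by $(2d+2)!$ and by the discriminant of $K$. Then $h$ takes only finitely many values on the good schemes over $\sO_K[1/N]$ whose $n$-th Betti number is at most $b$.
\end{prop}

\begin{proof}
Put $m=[K:\Q]$.

\smallskip
$a)$ ({\it Isogeny classes}). By \cite{Mo}, applied to $X$ as a $\Q$-scheme, all the $V_\ell(X)$ are semisimple. The representations $V_2(X)$ have bounded dimension, are unramified outside $N$, and are pure of weight $n$ with integral Frobenius polynomials. By Faltings' lemma \cite[Lemma 2.3]{LV}, they fall into finitely many isomorphism classes. We may therefore consider only those $X$ with $V_2(X)\cong V_2(X_0)$, for one fixed good $\sX_0$.

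For two such varieties, let $C(X,X')$ be the $\Q$-space of maps on Betti cohomology $H^n(X)\to H^n(X')$ induced by elements of $CH^d(X\times X')\otimes\Q$. Here Betti cohomology is taken for one fixed embedding of $K$. By $T_\ell(X\times X')$,
\begin{equation}\label{hom}
C(X,X')\otimes\Q_\ell=\Hom_{G_K}(V_\ell(X),V_\ell(X')).
\end{equation}
Invertibility is a Zariski open condition, so the case $\ell=2$ shows that $C(X_0,X)$ contains an isomorphism. Hence $V_\ell(X)\cong V_\ell(X_0)$ for every $\ell$.

\smallskip
$b)$ ({\it Small primes}). Apply Lemma \ref{det} with $w=n$ to $Z=X_0$, viewed as a $\Q$-scheme. Let $\Sigma$ be the set of primes which divide $N$ or are at most $\max(\ell_1,nmb+1)$.

The image of $\Z_\ell[G_K]$ in $\operatorname{End}V_\ell(X_0)$ is an order in a semisimple algebra. By the Jordan--Zassenhaus theorem, $V_\ell(X_0)$ has finitely many stable lattices up to isomorphism. It is thus enough to prove that $h(\sX)=h(\sX')$ whenever
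$$\Lambda_\ell(X)\cong\Lambda_\ell(X')\quad\text{as $G_K$-modules, for all $\ell\in\Sigma$.}$$

In that case, \eqref{hom} and weak approximation give $\varphi\in C(X,X')$ which induces an isomorphism $\Lambda_\ell(X)\to\Lambda_\ell(X')$ for each $\ell\in\Sigma$. It is an isomorphism on $H^n$ in every cohomology theory, and on Hodge cohomology in degree $n$ it is defined over $K$. We use it to identify the rational cohomologies of $X$ and $X'$, and we compute both heights with the same $s$. A prime mark denotes the lattices and norms attached to $\sX'$.

Let $\ell\in\Sigma$. The two norms above $\ell$ coincide: by definition if $\ell\mid N$, and by (F1) and (F2) otherwise.

\smallskip
$c)$ ({\it Large primes}). Let $\ell\notin\Sigma$. A $G_K$-stable lattice $T\subset V_\ell(X)$ defines, at each $v\mid\ell$, a lattice
$$\lambda_v(T)=\bigotimes_a(\det\gr^aM_v(T))^{\otimes a},$$
and hence norms $\|\cdot\|_{\sigma,T}$. By (F2), the norms of $\sX$ and $\sX'$ are those attached to $\Lambda_\ell$ and $\Lambda'_\ell$. We claim that for any two stable lattices,
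\begin{equation}\label{index}
\sum_{\sigma:K\to\C_\ell}\log\frac{\|s\|_{\sigma,T'}}{\|s\|_{\sigma,T}}=\frac{nm}2\log[T:T'],
\end{equation}
where $[T:T']=[T:T\cap T']/[T':T\cap T']$.

Both sides are additive in chains of lattices, so we may assume $\ell T\subset T'\subset T$. Put $Q=T/T'$ and $r=\dim Q$. Let $t_v$ be the integer given by (F1) at $v$. Then $\lambda_v(T')=\ell^{t_v}\lambda_v(T)$. So the left side of \eqref{index} is $t\log\ell$, where
$$t=\sum_{v\mid\ell}[K_v:\Q_\ell]\,t_v .$$
Since $\ell$ is unramified in $K$, inertia at $\ell$ acts on $\det\Ind_{G_K}^{G_\Q}Q$ by $\omega^{-t}$. By the Brauer--Nesbitt theorem, every simple constituent of $\Ind Q$ is a subquotient of $H^n(\bar Z,\F_\ell)$. Lemma \ref{det} therefore says that the same character of inertia is $\omega^{-nmr/2}$. Thus $t\equiv nmr/2$ modulo $\ell-1$. Both integers lie in $[0,nmb]$, so they are equal. This proves \eqref{index}.

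\smallskip
$d)$ ({\it Infinite places}). For every $\sigma:K\to\C$, the index $[\Lambda_\sigma:\Lambda'_\sigma]$ equals
$$I=\prod_{\ell\notin\Sigma}[\Lambda_\ell:\Lambda'_\ell].$$
So $\epsilon'=\pm I\epsilon$ and $\|s\|'_\sigma=I^{-n/2}\|s\|_\sigma$. The infinite places contribute $\frac n2\log I$ to $h(\sX')-h(\sX)$. By $b)$ and \eqref{index}, the finite places contribute $-\frac n2\log I$.
\end{proof}

\subsection{Comparison with a Weil height.}\label{weil}
This subsection is unconditional. Let $P$ be a smooth projective geometrically connected variety over a number field $k$. Let $D\subset P$ be a divisor with simple normal crossings, and $Y=P\setminus D$. Let $f$ be a smooth projective family over $Y$ whose $n$-th cohomology has unipotent local monodromy along $D$.

Let $E$ be Deligne's canonical extension to $P$ of the Gauss--Manin bundle in degree $n$. The Hodge filtration extends to a filtration of $E$ by subbundles. The {\it Griffiths bundle} is
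$$\sL=\bigotimes_a(\det\gr^aE)^{\otimes a}.$$
We use two results from Hodge theory.

\smallskip
(H1) Near a point where $D$ is given by $z_1\cdots z_c=0$, the Hodge norms of a local generator of $\sL$ and of its dual are bounded by a power of $-\log|z_1\cdots z_c|$ \cite{CKS}.

(H2) If the period map is an immersion at some point, then $\sL$ is big (see \cite[\S6]{BBT}).

\smallskip
Take $N$ so divisible that all these data spread out over $\sO_k[1/N]$. This means that $P$ has a projective model, $Y$ extends to an open subscheme $\sY$ of it, and $f$ extends to a smooth projective $\sX\to\sY$ whose Hodge cohomology is locally free and commutes with base change. We also ask that $\sL$ extend to the model of $P$, and that the extension be given on $\sY$ by the formula which defines $\lambda$.

Let $h_\sL$ be an absolute Weil height for $\sL$, and let $h_A\geq0$ be one for an ample bundle $A$.

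\begin{prop}\label{comp}
There is a constant $C$ such that, for all finite extensions $L/k$ and all $y\in\sY(\sO_L[1/N])$,
$$|h_\sL(y)-h(\sX_y)|\leq C\log(2+h_A(y)).$$
\end{prop}

\begin{proof}
We compute $h_\sL$ with the given model away from $N$, with any model above $N$, and with continuous metrics at infinity. Away from $N$, the two norms on $\sL_y=\lambda(\sX_y)$ are the same. Finitely many places of $k$ remain.

\smallskip
$a)$ ({\it A place $v$ above $\ell\mid N$}). The local system $\bL=R^nf_*\Z_\ell/\text{torsion}$ on $Y_{k_v}$ is de Rham, and it corresponds to the filtered Gauss--Manin connection \cite[Theorem 8.8]{Sch}. Extend $\bL$ to the pro-Kummer-\'etale site of the log adic space $(P,D)_{k_v}$. Since the local monodromy is unipotent, the comparison extends to a filtered horizontal isomorphism
$$E\otimes\sO\mathbb B_{dR,\log}\cong\bL\otimes\sO\mathbb B_{dR,\log};$$
see \cite[Theorems 3.2.7 and 3.2.12, and \S3.4]{DLLZ}. Taking $\gr^0$ gives an isomorphism
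$$\bigoplus_a\gr^aE\otimes\sO\C_{\log}(-a)\cong\bL\otimes\sO\C_{\log}$$
compatible with Higgs fields.

The Higgs field of $\gr E$ lowers $a$, so the partial sums over $a\leq c$ are stable. By the Poincar\'e lemma \cite[\S2.4]{DLLZ}, the Higgs complex of $\sO\C_{\log}$ is a resolution of $\widehat\sO$. Passing to kernels, we obtain an increasing filtration of $\bL\otimes\widehat\sO$ with graded pieces $\gr^aE\otimes\widehat\sO(-a)$. By functoriality, its fibre at a geometric point above $y$ is the filtration used in $ii)$ for $X_y$.

Since $P$ is quasi-compact, it is covered in this site by finitely many quasi-compact objects $U$ with the following properties. The local systems $\bL$ and $\Z_\ell(1)$ are trivial on $U$. The object $U$ lies over an affinoid on which each $\gr^aE$ has a basis. Finally, these bases lift on $U$ to the corresponding steps of the filtration.

The lifts form a basis of $\bL\otimes\widehat\sO$. It differs from a $\Z_\ell$-basis of $\bL$ by an invertible matrix $g$ over $\widehat\sO(U)$. As $U$ is quasi-compact, the entries of $g$ and $g^{-1}$ are bounded. So at all $\C_\ell$-points of $U$, the two bases define norms whose ratio is bounded above and below uniformly. The same then holds for the subquotient norms and their determinants. Hence the place $v$ contributes $O(1)$, independently of $L$ and $y$.

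\smallskip
$b)$ ({\it Infinite places}). Choose a polarization of the variation. The Hodge norm of $\epsilon$ depends only on the discriminant of the polarization. So the norm in $iii)$ is a constant multiple of the Hodge norm.

Let $\delta_\sigma\geq0$ be local heights for $D$. By (H1), the embedding $\sigma$ contributes $O(\log(2+\delta_\sigma(y)))/[L:\Q]$. The average of the $\delta_\sigma(y)$ over $\sigma:L\to\C$ is at most $h_D(y)+O(1)$, which is $O(1+h_A(y))$. The concavity of the logarithm finishes the proof.
\end{proof}

\subsection{Finiteness of integral points.}

\begin{thm}\label{main}
Conjecture \ref{tate} implies Conjecture \ref{shaf}.
\end{thm}

\begin{proof}
Suppose that $x_1,x_2,\ldots\in\sM(\sO_K[1/N])$ are pairwise non-isomorphic over $\bar K$. We are free to replace $N$ by a multiple and to pass to a subsequence.

There is a finite surjection $M\to\sM$ from a scheme \cite[Theorem 2.7]{EHKV}. The $x_i$ lift to distinct points of $M(\bar\Z[1/N])$ of bounded degree. After passing to a subsequence, the lifts are Zariski dense in an irreducible subvariety $M'\subset M_{\bar\Q}$ of positive dimension.

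Use Chow's lemma and resolution of singularities, and then trivialize the cohomology lattice modulo $3$. This gives a proper, surjective, generically finite map $Y\to M'$, with $Y=P\setminus D$ as in \S\ref{weil} over some number field $k$. Since the family is Torelli, the period map of $Y$ is an immersion at some point.

Enlarge $N$ so that Propositions \ref{fin} and \ref{comp} apply, the schemes $\sX_{x_i}$ are good, and $\sY\to M$ is proper. Discard the points over which $Y\to M'$ is not finite. The others lift to a Zariski dense set of points $y_i\in Y(\bar\Q)$ of bounded degree. By properness, $y_i\in\sY(\bar\Z[1/N])$.

The numbers $h(\sX_{y_i})=h(\sX_{x_i})$ are bounded, by Proposition \ref{fin}. By (H2), there is a constant $c>0$ such that $h_A\leq c\,h_\sL+O(1)$ outside a proper closed subset $B\subset P$. For $y_i\notin B$, Proposition \ref{comp} now gives
$$h_A(y_i)\leq cC\log(2+h_A(y_i))+O(1).$$
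These points thus have bounded height and bounded degree. By Northcott's theorem there are finitely many of them, which contradicts density.
\end{proof}

\begin{cor}\label{forms}
Assume Conjecture \ref{tate}, and let $d\geq1$ and $\delta\geq3$.

$1)$ The smooth hypersurfaces of degree $\delta$ in $\mathbb P^{d+1}$ over $\sO_K[1/N]$ fall into finitely many classes under $PGL_{d+2}(\bar K)$.

$2)$ The forms of degree $\delta$ in $\Z[x_0,\ldots,x_{d+1}]$ with a given discriminant $\Delta\neq0$ fall into finitely many classes under $SL_{d+2}(\Z)$.
\end{cor}

\begin{proof}
Smooth hypersurfaces of degree at least $3$ are stable in the sense of invariant theory. So their moduli stack is separated and Deligne--Mumford, after inverting finitely many primes. The universal family is Torelli \cite{Gr}, except for cubic surfaces. For these, $1)$ is a theorem of Scholl \cite{Sl}. This proves $1)$.

A form of discriminant $\Delta$ defines a smooth hypersurface over $\Z[1/\Delta]$. By $1)$ and the homogeneity of the discriminant, such forms lie in finitely many orbits of $SL_{d+2}(\C)$. These orbits are closed. The integral points of a closed orbit form finitely many $SL_{d+2}(\Z)$-orbits \cite[Theorem 6.9]{BH}.
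\end{proof}

\begin{rem}
For binary forms, $2)$ is the unconditional theorem of Birch and Merriman. Theorem \ref{main} also applies to moduli of polarized Calabi--Yau manifolds. If $\sM$ is a projective scheme, it gives the finiteness of $\sM(K)$, as the Bombieri--Lang conjecture predicts.
\end{rem}

\section{Semisimplicity modulo $\ell$}

\subsection{The statement.}
Let $X$ be a smooth projective $\Q$-scheme of pure dimension $d>0$. A variety over a number field is treated as a $\Q$-scheme. Let $G\subset GL(H^*(X(\C),\Q))$ be its motivic Galois group \cite{A96}. This group is reductive and fixes algebraic classes, and $G(\Q_\ell)$ contains the image $\Gamma_\ell$ of $G_\Q$.

Let $G'$ be the derived group of $G^0$, and let $\tilde G$ be the simply connected cover of $G'$. We spread these groups out over some $\Z[1/N]$.

\begin{thm}\label{modl}
Assume that for one prime $\ell_0$, $T_{\ell_0}(X^m)$ holds for all $m$.

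$1)$ For all large $\ell$, the $G_\Q$-module $H^*(\bar X,\F_\ell)$ is semisimple.

$2)$ Assume also that for each $m$ and $j$, algebraic classes span $H^{2j}(\bar X^m,\F_\ell(j))^{G_\Q}$ for all large $\ell$. Then $\Gamma_\ell$ contains the image of $\tilde G(\Z_\ell)$ for all large $\ell$.
\end{thm}

The conclusion of $2)$ gives Larsen's conjecture for $X$. That conjecture is known for a set of primes of density one \cite{La}, and for abelian varieties \cite{HL}.

A closed subgroup $H\subset G$ over a field of characteristic zero is called {\it observable} if it is the stabilizer of a vector in a representation of $G$. We use three facts from \cite[1.2, 1.3, 1.5 and the proof of 2.4]{A23}.

\smallskip
(O1) Suppose that whenever a character of $H$ is carried by a line in a representation of $G$, so is its inverse. Then $H$ is observable.

(O2) An observable subgroup which has the same invariants as $G$ in every representation is equal to $G$.

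(O3) Under the hypothesis of the theorem, $\Gamma_{\ell_0}$ is Zariski dense in $G_{\Q_{\ell_0}}$.

\subsection{The proof.}
As in \cite{CHT}, we pass to an ultraproduct. Fix a non-principal ultrafilter on the set of primes; ``most $\ell$'' refers to it. Let $F$ be the ultraproduct of the $\F_\ell$, which is a field of characteristic zero. Let $\Gamma\subset G(F)$ be the ultraproduct of the reductions $\bar\Gamma_\ell\subset G(\F_\ell)$, and let $H\subset G_F$ be its Zariski closure.

\smallskip
$a)$ ({\it $H$ is observable}). Every representation of $G_F$ is a direct summand of a sum of spaces $H^w(X^m)(j)\otimes F$. So a character $\chi$ as in (O1) is carried by a line in one of these spaces. This line is an ultraproduct of lines in $H^w(\bar X^m,\F_\ell(j))$, which are $G_\Q$-stable for most $\ell$.

Let $\tau$ be the character of $G$ on $\Q(1)$. By Lemma \ref{det}, $\chi^e=\tau^{e(j-w/2)}$ on $\Gamma$, hence on $H$. Thus $\chi^{-1}=\chi^{e-1}\tau^{-e(j-w/2)}$ is carried by a line in a representation of $G_F$, and (O1) applies.

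\smallskip
$b)$ ({\it $H$ has maximal rank}). The characteristic polynomials of the elements of a linear algebraic group form a constructible set whose dimension is the rank of the group. The Frobenius polynomials of $X$ have integer coefficients. By (O3) and Chebotarev's theorem, their Zariski closure has dimension $\operatorname{rk}G$. Each of them is also the characteristic polynomial of an element of $\Gamma$. Hence $\operatorname{rk}H=\operatorname{rk}G$.

\smallskip
$c)$ ({\it Proof of $1)$}). Work over $\bar F$. By $a)$ and $b)$, $H$ is the stabilizer of a vector $u$ fixed by a maximal torus $T$ of $G$. Let $B=UT$ be a Borel subgroup. The orbit $Bu=Uu$ is closed because $U$ is unipotent. So $Gu$ is closed, because $G/B$ is complete. By Matsushima's criterion, $H$ is reductive.

Suppose that for infinitely many $\ell$, some submodule $W_\ell\subset H^*(\bar X,\F_\ell)$ has no stable complement. Choose the ultrafilter to contain this set of primes. The ultraproduct of the $W_\ell$ is stable under $H$, so it has an $H$-stable complement. That complement is an ultraproduct of subspaces, which are stable complements of $W_\ell$ for most $\ell$. This is a contradiction.

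\smallskip
$d)$ ({\it Proof of $2)$}). By Lemma \ref{det}, $\Gamma$ has no invariants in $H^w(X^m)(j)\otimes F$ unless $w=2j$. For $w=2j$, the hypothesis says that its invariants are spanned by algebraic classes. So $H=G_F$ by (O2).

For $\Delta\subset GL_b(\F_\ell)$, let $\Delta^+$ be the subgroup generated by the elements $u$ of order $\ell$. Let $\Delta^{\exp}$ be the algebraic group generated by the corresponding one-parameter groups $t\mapsto\exp(t\log u)$. Nori \cite[Theorems B and C]{No} proved the following for $\ell$ large in terms of $b$. One has $\Delta^+=\Delta^{\exp}(\F_\ell)^+$, and $\Delta/\Delta^+$ has an abelian subgroup of index bounded in terms of $b$.

Let $H^+$ be the Zariski closure of the ultraproduct of the $\bar\Gamma_\ell^+$. It is normal in $H=G_F$ with virtually abelian quotient, so it contains $G'_F$. Each $\bar\Gamma_\ell^{\exp}$ is a product of at most $2b^2$ of its generating one-parameter groups, so it is cut out by equations of bounded degree. The ultraproducts of these equations vanish on $H^+$, hence on $G'_F$. Therefore $\bar\Gamma_\ell^{\exp}\supset G'_{\F_\ell}$ for most $\ell$. Since the ultrafilter was arbitrary, $\bar\Gamma_\ell\supset G'(\F_\ell)^+$ for all large $\ell$.

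Finally, the commutator map of $G^0$ lifts to a morphism $G^0\times G^0\to\tilde G$. Let $J\subset\tilde G(\Z_\ell)$ be the closed subgroup generated by its values on pairs of elements of $\Gamma_\ell\cap G^0(\Z_\ell)$. The image of $J$ in $G(\Z_\ell)$ lies in $\Gamma_\ell$. For large $\ell$, the group $\tilde G(\F_\ell)$ is a perfect central extension of $G'(\F_\ell)^+$, so $J$ maps onto $\tilde G(\F_\ell)$. For large $\ell$, no proper closed subgroup of $\tilde G(\Z_\ell)$ does so \cite{Va}. Hence $J=\tilde G(\Z_\ell)$. \qed

\begin{rem}
We do not know how to remove the extra hypothesis in $2)$. Steps $a)$ to $c)$ leave open the possibility that $H$ is a proper reductive subgroup of maximal rank, such as $SL_2\times SL_2$ in $Sp_4$.
\end{rem}

\end{document}
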